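\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{parskip}
\usepackage{mdframed}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\M{\mathsf{M}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bE{\mathbb{E}}
\def\zE{{}_0\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\sL{\mathscr{L}}
\def\L{\mathcal{L}}
\def\Lis{\mathcal{L}{\rm is}}
\def\MR{\mathcal{MR}}
\def\a{\mathfrak{a}}
\def\re{{\rm Re}\,}
\def\dom{{\rm dom}}
\def\dist{{\rm dist}}
\def\one{\mathbf{1}}

\title[Sharp maximal $L_p$-regularity]{Sharp maximal $L_p$-regularity of nonlocal parabolic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

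\begin{document}

\begin{abstract}
We consider fractional parabolic systems $\partial_t u+w\sL^\sigma u=f$ on an arbitrary Riemannian manifold, where $w$ is only measurable in space and time and $\lambda\leq w\leq\Lambda$. We prove that maximal $L_p$-regularity holds for all such $w$ if and only if $2K/(K+1)<p<2K/(K-1)$, where $K=\sqrt{\Lambda/\lambda}$, and that the $L_p$-norm of $(\partial_t-\sL^\sigma)(\partial_t+\sL^\sigma)^{-1}$ is exactly $\max\{p-1,1/(p-1)\}$. As applications, we obtain global solutions with large data for quasilinear systems of fractional porous medium type and for reaction-diffusion systems.
\end{abstract}

\maketitle

\section{Introduction}

Diffusion with long-range interactions is commonly modelled by fractional powers of elliptic operators. In many of these models, such as porous medium flows and mixtures of reacting species, the effective diffusivity depends on the unknown. Before a solution is known to be regular, usually nothing can be said about this diffusivity except that it lies between two constants.

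Maximal regularity is a standard tool for constructing solutions for a short time, and it applies to systems, where comparison arguments are not available. In order to use it for global questions, one needs estimates that do not depend on any modulus of continuity of the coefficients, and one needs to know for which exponents they hold.

In this article we settle this question for the equation
\begin{equation}\label{eq: main}
\left\{\begin{aligned}
\partial_t u+w\sL^\sigma u&=f &&\text{on}&&J\times\M;\\
u(0)&=u_0 &&\text{on}&&\M.
\end{aligned}\right.
\end{equation}
Here $J=(0,T)$, $(\M,g)$ is a Riemannian manifold, $u$ is a section of a tensor bundle $V$, $\sigma\in(0,1]$ and
\begin{equation}\label{eq: def L}
\sL u=\nabla^*(\a\nabla u)
\end{equation}
with a real measurable function $\a$ that is bounded and bounded away from zero. The coefficient $w$ may be scalar or may couple the components of $u$. We only assume that
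\begin{equation}\label{eq: w}
w:J\times\M\to{\rm End}(V)\ \text{ is measurable and Hermitian, }\quad \lambda\leq w\leq\Lambda,
\end{equation}
for two constants $0<\lambda\leq\Lambda$. Problem \eqref{eq: main} has maximal $L_p$-regularity if, for $u_0=0$ and every $f\in L_p(J\times\M,V)$, it has a unique solution with $u$, $\partial_tu$ and $\sL^\sigma u$ in $L_p(J\times \M,V)$.

For a scalar, time independent $w\in BC^r(\M)$, Roidos and Shao \cite{RS} proved maximal $L_q$-regularity of \eqref{eq: main} in $H^s_p(\M,V)$, $0\leq s<r$, on closed manifolds and, for $w$ with a limit at infinity, on $\R^n$. They deduced local well-posedness of quasilinear problems. Their method freezes the coefficient and needs its continuity. Continuity in space is also assumed in the $L_p$-theory for general kernels in \cite{DJK1,DJK2}.

For measurable $w$, the case $p=2$ is an energy estimate. It is the basis of the duality method for reaction-diffusion systems, cf. \cite{PS,Pierre}. Ca\~nizo, Desvillettes and Fellner \cite{CDF} extended it, for the Laplacian, to those $p$ for which $\Lambda-\lambda$ is small compared with the reciprocal of the maximal regularity constant of the heat equation. Constants of this kind are finite by the theorem of Lamberton \cite{Lam}, and explicit upper bounds were recently obtained by Egert, Giesselmann and Hoffmann \cite{EGH}. In the opposite direction, Krylov \cite{Kry} gave counterexamples in one space dimension for $p\notin[3/2,3]$. To our knowledge, the range of exponents belonging to given $\lambda<\Lambda$ was not known, even for the heat operator on the line.

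The main contribution of this article, Theorem~\ref{thm: main}, consists of two sharp statements. Let $p^*=\max\{p,p/(p-1)\}$. First,
\begin{equation}\label{eq: intro norm}
\big\|(\partial_t-\sL^\sigma)(\partial_t+\sL^\sigma)^{-1}\big\|_{\L(L_p(J\times\M,V))}=p^*-1,\qquad 1<p<\infty .
\end{equation}
Second, \eqref{eq: main} has maximal $L_p$-regularity for every $w$ satisfying \eqref{eq: w} if and only if
\begin{equation}\label{eq: intro range}
\frac{2K}{K+1}<p<\frac{2K}{K-1},\qquad K=\sqrt{\Lambda/\lambda}.
\end{equation}
Outside this interval, and at both endpoints, it fails for a scalar $w$ taking only the values $\lambda$ and $\Lambda$. At the upper endpoint, bounded right hand sides still give $\partial_tu$ and $\sL^\sigma u$ in weak $L_p$, cf. Proposition~\ref{prop: endpoint}. The answer does not depend on $\sigma$, $\a$, the bundle, the dimension or the geometry of $\M$. In fact, the positive statements hold for the generator of every symmetric contraction semigroup. We treat only equal exponents in space and time.

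The interval \eqref{eq: intro range} is the one found by Astala \cite{Ast} and by Astala, Iwaniec and Saksman \cite{AIS} for elliptic equations in the plane, by means of quasiconformal mappings. Likewise, \eqref{eq: intro norm} is a parabolic counterpart of the formula that Iwaniec \cite{Iwa} conjectured in 1982 for the Beurling--Ahlfors transform; see Remark~\ref{rem: local}.

Our proof uses three known ideas. The first is Burkholder's function for martingale transforms \cite{Bur1,Bur2}, in the form studied by Baernstein and Montgomery-Smith \cite{BMS}. The second is to replace the Calder\'on--Zygmund decomposition by an obstacle problem, as Ouyang, Spector and Stockdale \cite{OSS} did for the weak type bound of the Riesz transforms; the underlying $L_1$-estimates go back to Brezis and Strauss \cite{BS}. The third is the staircase laminate, cf. \cite{Far,AFS,BSV}. The difficulty caused by nonlocality is that $\sL^\sigma z$ does not vanish on the set where $z$ does. Our key observation is that the resulting loss in Burkholder's function is exactly compensated by a surplus in Kato's inequality.

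The article is arranged as follows. Section~\ref{sec: prelim} fixes the function spaces and collects what we need about semigroups and Burkholder's function. In Section~\ref{sec: sums}, we prove an inequality for sums of bounded operators. In Section~\ref{sec: constant}, we derive from it the upper bound in \eqref{eq: intro norm}. Section~\ref{sec: MR} treats measurable coefficients and proves optimality. Section~\ref{sec: appl} contains two applications to the global existence of solutions of nonlinear systems.

\textbf{Notations:} For Banach spaces $X$ and $Y$, $\L(X,Y)$ is the space of bounded linear maps, $\L(X)=\L(X,X)$, and $\Lis(X,Y)$ is the set of isomorphisms. The domain of an operator $\cA$ is $\dom(\cA)$. We write $\|\cdot\|_p$ for the $L_p$-norm and $\langle\cdot,\cdot\rangle$ for the $L_2$-inner product when the measure space is clear. Further, $\one_E$ is the indicator function of $E$, and $a_j\asymp b_j$ means that $a_j/b_j$ lies between two positive constants.

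\section{Preliminaries}\label{sec: prelim}

\subsection{Function spaces}

The following conventions remain in force throughout.
\smallskip
\begin{mdframed}
\begin{itemize}
\item $(\M,g)$ is an $n$-dimensional Riemannian manifold without boundary, not necessarily complete, and $\mu$ is its volume measure.
\item $V$ is a Hermitian vector bundle of rank $N$ with a metric connection $\nabla$, e.g. a complexified tensor bundle or $\M\times\C^N$. Its inner product and norm are $(\cdot|\cdot)$ and $|\cdot|$.
\item $1<p<\infty$, $\sigma\in(0,1]$, and $J=(0,T)$ with $0<T<\infty$.
\item $\gamma=\sqrt{\lambda\Lambda}$, $K=\sqrt{\Lambda/\lambda}$, $k=\frac{K-1}{K+1}$, $p_-=\frac{2K}{K+1}$, and $p_+=\frac{2K}{K-1}$, with $p_+=\infty$ if $K=1$.
\end{itemize}
\end{mdframed}

A measurable orthonormal frame identifies $L_p(\M,V)$ isometrically with $L_p(\M,\C^N)$. Note that
\begin{equation}\label{eq: equiv}
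p_-<p<p_+\quad\Longleftrightarrow\quad p^*<p_+\quad\Longleftrightarrow\quad k(p^*-1)<1 .
\end{equation}
Let $\cA$ be a closed, densely defined operator in $X_0=L_p(\M,V)$, and let $X_1=\dom(\cA)$ carry the graph norm. We put
$$
\bE_0(J)=L_p(J,X_0),\qquad \bE_1(J)=H^1_p(J,X_0)\cap L_p(J,X_1),
$$
and $\zE_1(J)=\{u\in\bE_1(J):u(0)=0\}$. With $X_{1/p,p}=(X_0,X_1)_{1-1/p,p}$, we have
\begin{equation}\label{eq: trace}
\bE_1(J)\hookrightarrow C([0,T],X_{1/p,p}),
\end{equation}
and $u\mapsto u(0)$ maps $\bE_1(J)$ onto $X_{1/p,p}$, cf. \cite[Section~III.4.10]{Ama}. We write
$$
w\cA\in\MR_p(J)\quad\text{if}\quad \partial_t+w\cA\in\Lis(\zE_1(J),\bE_0(J)).
$$
By the surjectivity of the trace, this is equivalent to unique solvability in $\bE_1(J)$ for all data $(f,u_0)\in\bE_0(J)\times X_{1/p,p}$.

\subsection{Functional analytic tools}

\begin{definition}\label{def: scg}
A nonnegative self-adjoint operator $\cA$ in $L_2(\M,V)$ is a {\em symmetric contraction generator} if
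$$
\|e^{-t\cA}u\|_1\leq\|u\|_1,\qquad t\geq0,\quad u\in L_1(\M,V)\cap L_2(\M,V).
$$
It is {\em locally compact} if there is a set $E\subset\M$ with $0<\mu(E)<\infty$ such that $(1+\cA)^{-1}\one_E$ is compact on $L_2(\M,V)$.
\end{definition}

By duality and interpolation, $e^{-t\cA}$ is then contractive for all $L_r$-norms, $1\leq r\leq\infty$, and it induces a strongly continuous semigroup on $L_p(\M,V)$. The negative generator of this semigroup is again denoted by $\cA$. The resolvents for different $p$ are consistent. The positive results of Sections~\ref{sec: constant} and \ref{sec: MR} use only Definition~\ref{def: scg}, so that there $(\M,\mu)$ may be any $\sigma$-finite measure space.

We realize \eqref{eq: def L} as the self-adjoint operator of the form $\int_\M\a(\nabla u|\nabla v)\,d\mu$ on the closure of $C_0^\infty(\M,V)$ in $H^1_2(\M,V)$. The next lemma is well known, cf. \cite{HSU} and the proof of \cite[Theorem~3.1]{RS}.

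\begin{lem}\label{lem: L}
$\sL^\sigma$ is a locally compact symmetric contraction generator.
\end{lem}
\begin{proof}
Let $f\in L_1\cap L_2$, $t>0$, $u=(1+t\sL)^{-1}f$ and $h=(|u|^2+\varepsilon^2)^{1/2}$. Then $u/h$ belongs to the form domain, and
\begin{equation}\label{eq: Kato local}
\re\big(\nabla u\,|\,\nabla(u/h)\big)=h^{-1}|\nabla u|^2-h^{-3}|\re(\nabla u|u)|^2\geq0 .
\end{equation}
Testing the equation for $u$ with $u/h$ gives $\int|u|^2/h\,d\mu\leq\|f\|_1$. Letting $\varepsilon\to0$, we get $\|u\|_1\leq\|f\|_1$. By Euler's formula and Fatou's lemma, $e^{-t\sL}$ is an $L_1$-contraction. The same is true for $e^{-t\sL^\sigma}$, which by subordination is an average of the operators $e^{-s\sL}$ with respect to a probability measure.

Let $E$ be a small geodesic ball. By Rellich's theorem, $\one_E(1+\sL)^{-1}$ is compact. Hence $\one_E\varphi(\sL)$ is compact for every continuous $\varphi$ with compact support and, by uniform approximation, for $\varphi(\xi)=(1+\xi^\sigma)^{-1}$. It remains to take adjoints.
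\end{proof}

If $\M$ is closed or $\M=\R^n$, $V$ is a tensor bundle and $\a\in BC^\infty(\M)$, then for $\cA=\sL^\sigma$ we have, by \cite[Sections~2--4]{RS},
\begin{equation}\label{eq: domains}
X_1=H^{2\sigma}_p(\M,V),\qquad X_{1/p,p}=B^{2\sigma-2\sigma/p}_{p,p}(\M,V).
\end{equation}

\subsection{Burkholder's function}

For $x,y\in\C^N$, let $\rho=|x|+|y|$ and
$$
\Theta(x,y)=\begin{cases}|x|^2-|y|^2&\text{if }\rho\leq1,\\ 2|x|-1&\text{if }\rho>1.\end{cases}
$$
This function is continuous and $|\Theta|\leq\min\{\rho^2,2\rho\}$. In particular, $(x,y)\mapsto\int\Theta(x,y)$ is continuous on $L_2\times L_2$. Part (iii) of the following lemma is taken from \cite{Bur2,BMS}; we include the short proof.

\begin{lem}\label{lem: Theta}
{\em (i)} $\Theta(x,y)\geq2|x|-1$ for all $x,y$, and $\Theta(x,y)\geq|x|^2-|y|^2$ if $|x|\leq1$.\\
{\em (ii)} $|\Theta(x+d,y\pm d)-\Theta(x,y)|\leq2|d|$ for all $x,y,d\in\C^N$.\\
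{\em (iii)} Let $(Z,\nu)$ be a $\sigma$-finite measure space, $1<p<2$ and $x,y\in L_p(Z,\C^N)$. If $\int_Z\Theta(x/s,y/s)\,d\nu\geq0$ for all $s>0$, then $\|y\|_p\leq(p^*-1)\|x\|_p$.
\end{lem}
\begin{proof}
(i) Both inequalities follow from $(2|x|-1)-(|x|^2-|y|^2)=|y|^2-(1-|x|)^2$.

(ii) Let $x_t=x+td$ and $y_t=y\pm td$. By convexity, the set of $t\in[0,1]$ with $|x_t|+|y_t|\leq1$ is an interval, possibly empty. On this interval,
$$
\Big|\frac{d}{dt}\Theta(x_t,y_t)\Big|=2\,|\re(x_t\mp y_t|d)|\leq2|d|.
$$
On the rest of $[0,1]$, $\Theta(x_t,y_t)=2|x_t|-1$ has Lipschitz constant at most $2|d|$.

(iii) Put $\beta=p^*-1=1/(p-1)$. Splitting the integral at $s=\rho$, we find
$$
\int_0^\infty s^{p-1}\Theta(x/s,y/s)\,ds=\frac{2}{p(2-p)}\,(\beta|x|-|y|)\,\rho^{p-1}.
$$
The integral of the absolute value is at most $C\rho^p$. Therefore, by Fubini's theorem, $\int_Z(|y|-\beta|x|)\rho^{p-1}d\nu\leq0$. The assertion now follows from
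$$
|y|^p-\beta^p|x|^p\leq p^{2-p}(|y|-\beta|x|)\rho^{p-1}.
$$
By homogeneity, this says that $\varphi(s)=(1-s)^p-\beta^ps^p-p^{2-p}(1-p^*s)\leq0$ on $[0,1]$. There is $s_0\in(1/p^*,1)$ such that $\varphi$ is concave on $[0,s_0]$ and convex on $[s_0,1]$. Moreover, $\varphi(1/p^*)=\varphi'(1/p^*)=0$. Finally, $\varphi(1)\leq0$, because $p^{2-p}(p-1)^{p-1}\leq(2-p)p+(p-1)^2=1$ by the weighted inequality of arithmetic and geometric means.
\end{proof}

\section{An obstacle problem and sums of operators}\label{sec: sums}

In this section, $(Z,\nu)$ is a $\sigma$-finite measure space and $Y=L_1(Z,\C^N)\cap L_2(Z,\C^N)$, with the norm $\max\{\|\cdot\|_1,\|\cdot\|_2\}$. We consider two operators
\begin{equation}\label{eq: Bj}
B_j=\alpha_j(1-T_j),\qquad\alpha_j>0,\quad j=1,2,
\end{equation}
where $T_1,T_2:Y\to Y$ are linear and, for some $\vartheta<1$,
\begin{equation}\label{eq: Tj}
\|T_1v\|_r\leq\vartheta\|v\|_r,\qquad\|T_2v\|_r\leq\|v\|_r,\qquad v\in Y,\quad r=1,2.
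\end{equation}
Put $\alpha=\alpha_1+\alpha_2$ and $R=\alpha_1T_1+\alpha_2T_2$. Since $\|R\|_{\L(Y)}<\alpha$, the operator $B_1+B_2=\alpha-R$ is invertible on $Y$.

\begin{lem}\label{lem: obstacle}
For every $f\in Y$, there exist $z,\zeta\in Y$ such that, with $\Omega=\{z\neq0\}$,
\begin{equation}\label{eq: obstacle}
(B_1+B_2)z+\zeta=f,\qquad|\zeta|\leq1,\qquad\zeta=z/|z|\ \text{ on }\Omega .
\end{equation}
Moreover, $\nu(\Omega)<\infty$ and
\begin{equation}\label{eq: surplus}
\nu(\Omega)+\int_{Z\setminus\Omega}\big(|B_1z|+|B_2z|\big)\,d\nu\leq\int_\Omega|f|\,d\nu .
\end{equation}
\end{lem}
\begin{proof}
Let $\pi(\xi)=\xi/\max\{1,|\xi|\}$ be the metric projection of $\C^N$ onto its closed unit ball. The map ${\rm id}-\pi$ is $1$-Lipschitz and vanishes at $0$. Hence
$$
z\mapsto\alpha^{-1}({\rm id}-\pi)(f+Rz)
$$
is a strict contraction of $Y$. Let $z$ be its fixed point and $\zeta=\pi(f+Rz)\in Y$. Then $\alpha z=f+Rz-\zeta$ and $|\zeta|\leq1$. Where $z\neq0$, we have $|f+Rz|>1$, and $z$ is a positive multiple of $f+Rz$. This proves \eqref{eq: obstacle}, and $\nu(\Omega)\leq\|\zeta\|_1<\infty$.

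Since $\|T_jz\|_1\leq\|z\|_1$ and $B_jz=-\alpha_jT_jz$ on $Z\setminus\Omega$, we obtain
\begin{align*}
\int_\Omega\re(B_jz|\zeta)\,d\nu&\geq\alpha_j\Big(\|z\|_1-\int_\Omega|T_jz|\,d\nu\Big)\\
&\geq\alpha_j\int_{Z\setminus\Omega}|T_jz|\,d\nu=\int_{Z\setminus\Omega}|B_jz|\,d\nu .
\end{align*}
Taking the inner product of the equation in \eqref{eq: obstacle} with $\zeta$ and integrating its real part over $\Omega$ gives \eqref{eq: surplus}.
\end{proof}

\begin{theorem}\label{thm: sums}
Assume \eqref{eq: Bj}, \eqref{eq: Tj} and
\begin{equation}\label{eq: acute}
\re\langle B_1v,B_2v\rangle\geq0,\qquad v\in Y.
\end{equation}
Then, for all $u\in Y$,
\begin{equation}\label{eq: Theta sums}
\int_Z\Theta\big((B_1+B_2)u,(B_1-B_2)u\big)\,d\nu\geq0 .
\end{equation}
Consequently, $\|(B_1-B_2)u\|_p\leq(p^*-1)\|(B_1+B_2)u\|_p$ for $1<p\leq2$.
\end{theorem}
\begin{proof}
Let $f=(B_1+B_2)u$ and $y=(B_1-B_2)u$. Take $z$, $\zeta$ and $\Omega$ from Lemma~\ref{lem: obstacle}, and put
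$$
v=u-z,\qquad\eta=(B_1-B_2)v,\qquad d_j=B_jz .
$$
Then $(B_1+B_2)v=\zeta$ and
\begin{equation}\label{eq: zigzag}
(f,y)=(\zeta,\eta)+(d_1,d_1)+(d_2,-d_2).
\end{equation}
On $\Omega$, we use the first inequality of Lemma~\ref{lem: Theta}~(i) and \eqref{eq: surplus}:
$$
\int_\Omega\Theta(f,y)\,d\nu\geq2\int_\Omega|f|\,d\nu-\nu(\Omega)\geq\nu(\Omega)+2\int_{Z\setminus\Omega}(|d_1|+|d_2|)\,d\nu .
$$
On $Z\setminus\Omega$, we use \eqref{eq: zigzag}, Lemma~\ref{lem: Theta}~(ii) twice, and then the second inequality of Lemma~\ref{lem: Theta}~(i), which applies because $|\zeta|\leq1$:
$$
\int_{Z\setminus\Omega}\Theta(f,y)\,d\nu\geq\int_{Z\setminus\Omega}(|\zeta|^2-|\eta|^2)\,d\nu-2\int_{Z\setminus\Omega}(|d_1|+|d_2|)\,d\nu .
$$
When the two estimates are added, the terms containing $d_1$ and $d_2$ cancel. Since $|\zeta|=1$ on $\Omega$, we arrive at
$$
\int_Z\Theta(f,y)\,d\nu\geq\|\zeta\|_2^2-\|\eta\|_2^2=4\,\re\langle B_1v,B_2v\rangle\geq0 .
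$$
For $p<2$, the last assertion follows from Lemma~\ref{lem: Theta}~(iii), as \eqref{eq: Theta sums} also holds for $u/s$. For $p=2$, it is \eqref{eq: acute}.
\end{proof}

\begin{remark}\label{rem: local}
For differential operators no defect terms occur, and the special form of $B_1-B_2$ is not needed. For example, let $f\in L_2(\R^2,\C)$, $\delta>0$ and $\mathcal B_\delta=-(\partial_1-i\partial_2)^2(\delta-\Delta)^{-1}$. As the resolvents $(1-t\Delta)^{-1}$ do not increase the $L_1$-norm, $-\Delta+\partial\|\cdot\|_1$ is maximal monotone in $L_2$ by \cite[Proposition~2.17]{Bre}. Thus \eqref{eq: obstacle}, with $\delta-\Delta$ in place of $B_1+B_2$, has a solution $z\in H^2_2$, $\zeta\in L_2$. Testing as in \eqref{eq: Kato local} gives $|\Omega|\leq\int_\Omega|f|$. Moreover, $\nabla^2z=0$ a.e. outside $\Omega$, so that $(f,\mathcal B_\delta f)=(\zeta,\mathcal B_\delta\zeta)$ there. The above computation yields $\int\Theta(f,\mathcal B_\delta f)\geq\|\zeta\|_2^2-\|\mathcal B_\delta\zeta\|_2^2\geq0$. For $\delta\to0$, this is the inequality for the Beurling--Ahlfors transform proposed in \cite{BMS}, which implies the bound conjectured in \cite{Iwa}. This elliptic argument is a short step from \cite{OSS} and may well have been observed by others. We claim no priority for it, and it is not used below.
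\end{remark}

\section{The equation with constant coefficient}\label{sec: constant}

Let $\cA$ be a symmetric contraction generator and $Z=\R\times\M$. By means of the Fourier transform in $t$ and the spectral theorem, every bounded Borel function $m(\omega,\xi)$ on $\R\times[0,\infty)$ defines an operator $\widehat f(\omega)\mapsto m(\omega,\cA)\widehat f(\omega)$ on $L_2(Z,V)=L_2(\R,L_2(\M,V))$. If uniformly bounded symbols converge at all points with $\omega\neq0$, then the operators converge strongly, by dominated convergence. Let $S$ be the unitary operator with the symbol
$$
\frac{i\omega-\xi}{i\omega+\xi},\qquad\omega\neq0 .
$$
Its adjoint is $S^*=\mathcal RS\mathcal R$, where $\mathcal Rf(t)=f(-t)$.

\begin{prop}\label{prop: S}
For all $f\in L_2(Z,V)$,
\begin{equation}\label{eq: Theta S}
\int_Z\Theta(f,Sf)\geq0\qquad\text{and}\qquad\int_Z\Theta(Sf,f)\geq0 .
\end{equation}
If, in addition, $f\in L_p(Z,V)$, then $\|Sf\|_p\leq(p^*-1)\|f\|_p$.
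\end{prop}
\begin{proof}
For $h>0$, let $\tau_hv(t)=v(t-h)$ and
$$
B_1=h+\frac{1-\tau_h}{h},\qquad B_2=\frac{1-e^{-h\cA}}{h}.
$$
Then \eqref{eq: Bj} and \eqref{eq: Tj} hold with $T_1=(1+h^2)^{-1}\tau_h$ and $T_2=e^{-h\cA}$. The symbols of $B_1$ and $B_2$ are
$$
b_1=h+\frac{1-e^{-ih\omega}}{h},\qquad b_2=\frac{1-e^{-h\xi}}{h}.
$$
Since $\re b_1>0$ and $b_2\geq0$, condition \eqref{eq: acute} is satisfied, and the symbol of $S_h=(B_1-B_2)(B_1+B_2)^{-1}$ has modulus at most $1$. It converges to the symbol of $S$ as $h\to0$. Hence $S_hf\to Sf$ in $L_2$.

Let $f\in L_1\cap L_2$. Theorem~\ref{thm: sums}, applied to $u=(B_1+B_2)^{-1}f$, gives $\int\Theta(f,S_hf)\geq0$ and $\|S_hf\|_p\leq(p^*-1)\|f\|_p$ for $1<p\leq2$. Both inequalities pass to the limit, the second by Fatou's lemma. By density, they extend to $f\in L_2$ and to $f\in L_p\cap L_2$, respectively. They also hold for $S^*=\mathcal RS\mathcal R$. This gives the $L_p$-bound for $p>2$ by duality, and the second inequality in \eqref{eq: Theta S} because $f=S^*(Sf)$.
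\end{proof}

\begin{prop}\label{prop: constant}
We have $\cA\in\MR_p(J)$, and
\begin{equation}\label{eq: Cayley}
\|\partial_tu-\cA u\|_p\leq(p^*-1)\,\|\partial_tu+\cA u\|_p,\qquad u\in\zE_1(J).
\end{equation}
If $p=2$ and $f=\partial_tu+\cA u$ is extended by zero outside $J$, then $\partial_tu-\cA u=Sf$ on $J$.
\end{prop}
\begin{proof}
Let $f\in L_2(J\times\M,V)$ be extended by zero, and put
$$
u_\delta(t)=\int_{-\infty}^te^{-(t-s)(\cA+\delta)}f(s)\,ds,\qquad\delta>0 .
$$
Let $u$ be given by the same formula with $\delta=0$. The map $f\mapsto\cA u_\delta$ has the symbol $\xi/(i\omega+\delta+\xi)$. Hence $\cA u_\delta\to\frac12(f-Sf)$ in $L_2(Z,V)$ as $\delta\to0$, while $u_\delta\to u$ in $L_2(J\times\M,V)$. As $\cA$ is closed, $u$ is a strong solution in $L_2$, and on $J$
$$
\cA u=\tfrac12(f-Sf),\qquad\partial_tu=\tfrac12(f+Sf).
$$
If $f$ also lies in $L_p$, then so do $u$, $\cA u$ and $\partial_tu$, by Proposition~\ref{prop: S}. The consistency of the resolvents shows that $u\in\zE_1(J)$, and \eqref{eq: Cayley} holds for this $u$. Such $f$ are dense in $\bE_0(J)$, and $\|u\|_p\leq T\|f\|_p$. Therefore a solution satisfying \eqref{eq: Cayley} exists for every $f\in\bE_0(J)$. It is unique, since every solution in $\zE_1(J)$ is given by the variation of constants formula.
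\end{proof}

In particular, both $\|\partial_tu\|_p$ and $\|\cA u\|_p$ are at most $\frac{p^*}{2}\|\partial_tu+\cA u\|_p$.

\section{$L_p$-Maximal regularity}\label{sec: MR}

We now turn to coefficients satisfying \eqref{eq: w}. Throughout this section, $\cA$ is a symmetric contraction generator, and hence so is $\gamma\cA$. For $u\in\zE_1(J)$, put
$$
x=\partial_tu+\gamma\cA u,\qquad y=\partial_tu-\gamma\cA u,\qquad\chi=(\gamma+w)^{-1}(\gamma-w).
$$
The eigenvalues of $w/\gamma$ lie in $[1/K,K]$. Thus $|\chi|\leq k$, and the equation $\partial_tu+w\cA u=f$ is equivalent to
\begin{equation}\label{eq: Beltrami}
x+\chi y=2\gamma(\gamma+w)^{-1}f,\qquad\text{where}\quad|2\gamma(\gamma+w)^{-1}|\leq\frac{2K}{K+1}.
\end{equation}
This has the form of a Beltrami equation and is solved, as in \cite{AIS,CDF}, by a Neumann series.

\begin{prop}\label{prop: sufficient}
Suppose that $w$ satisfies \eqref{eq: w} and $p_-<p<p_+$. Then $w\cA\in\MR_p(J)$, and for all $u\in\zE_1(J)$
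\begin{equation}\label{eq: MR est}
\max\{\|\partial_tu\|_p,\gamma\|\cA u\|_p\}\leq\frac{Kp^*}{2K-(K-1)p^*}\,\|\partial_tu+w\cA u\|_p .
\end{equation}
\end{prop}
\begin{proof}
By Proposition~\ref{prop: constant}, $u\mapsto x$ is an isomorphism from $\zE_1(J)$ onto $\bE_0(J)$, and the map $x\mapsto\chi y$ has norm at most $k(p^*-1)$. By \eqref{eq: equiv}, this number is less than $1$. So \eqref{eq: Beltrami} is uniquely solvable, and
$$
\|x\|_p\leq\frac{2K}{K+1}\cdot\frac{\|f\|_p}{1-k(p^*-1)}=\frac{2K}{2K-(K-1)p^*}\,\|f\|_p .
$$
It remains to note that $\|x\pm y\|_p\leq p^*\|x\|_p$.
\end{proof}

\begin{remark}
The same proof applies to every measurable, not necessarily Hermitian, $w$ with $|(\gamma-w)\xi|\leq k|(\gamma+w)\xi|$ for all $\xi\in V$.
\end{remark}

At the upper endpoint we have a weak type estimate.

\begin{prop}\label{prop: endpoint}
Suppose that $w$ satisfies \eqref{eq: w} with $K>1$. Let $f\in L_2\cap L_\infty(J\times\M,V)$, and let $u$ be the solution of $\partial_tu+w\cA u=f$, $u(0)=0$, given by Proposition~\ref{prop: sufficient} for $p=2$. Then, with $C$ depending only on $K$,
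$$
\big|\{|\partial_tu|+\gamma|\cA u|>s\}\big|\leq C\,\|f\|_2^2\,\|f\|_\infty^{p_+-2}\,s^{-p_+},\qquad s>0 .
$$
\end{prop}
\begin{proof}
Extend $x$ by zero to $Z=\R\times\M$. By Proposition~\ref{prop: constant}, $y$ is extended by $y=Sx$, where $S$ is formed with $\gamma\cA$. Let $\rho=|x|+|y|$ and $M=\|f\|_\infty$; we may assume that $M>0$. From the second inequality in \eqref{eq: Theta S} and $\|x\|_2=\|y\|_2$, we get for every $s>0$
$$
0\geq\int_Z\big(|y|^2-|x|^2-s^2\Theta(y/s,x/s)\big)=\int_Z(\rho-s)_+(|y|-|x|-s).
$$
By \eqref{eq: Beltrami}, $|x|\leq k|y|+2KM/(K+1)$ on $Z$. This means that $|y|-|x|\geq\rho/K-2M$. Put
$$
\Psi(s)=\int_Z(\rho-s)_+^2,\qquad D(s)=(K-1)s+2KM .
$$
Then the last two inequalities give $\Psi\leq D\int_Z(\rho-s)_+=-\frac12D\Psi'$. Hence $\Psi D^{2/(K-1)}$ is nonincreasing, and
$$
s^2\,|\{\rho>2s\}|\leq\Psi(s)\leq\|\rho\|_2^2\Big(\frac{2KM}{(K-1)s}\Big)^{2/(K-1)} .
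$$
Since $2/(K-1)=p_+-2$, $\|\rho\|_2\leq2\|x\|_2\leq2K\|f\|_2$ and $|\partial_tu|+\gamma|\cA u|\leq\rho$, the assertion follows.
\end{proof}

We next show that the range of $p$ cannot be enlarged. Let $\nu$ be a finitely supported probability measure on $\R^2$, and let $P=\theta P_1+(1-\theta)P_2$ be one of its atoms, where $0<\theta<1$ and $P_1-P_2$ is parallel to a coordinate axis. To {\em split} $P$ means to move the fractions $\theta$ and $1-\theta$ of its mass to $P_1$ and $P_2$. A {\em laminate} is a measure obtained from the unit mass at the origin by finitely many splittings.

Assume that $\cA$ is locally compact, with $E$ as in Definition~\ref{def: scg}, and fix a measurable section $e$ of $V$ with $|e|=1$. For an open interval $I\subset J$, consider the linear space
$$
\cG_I=\{(\cA u,-\partial_tu):u\in\zE_1(J),\ u=0\text{ outside }I\}\subset\bE_0(J)^2 .
$$
A {\em box} is a set $I'\times E'$ of positive measure, with an interval $I'\subset I$ and a measurable set $E'\subset E$.

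\begin{lem}\label{lem: realize}
Let $\nu$ be a laminate and $\varepsilon>0$. There is a function $(a,b):J\times\M\to\R^2$ that vanishes outside $I\times E$, is constant on each box of a finite partition of $I\times E$, has distribution $\nu$ with respect to the normalized measure on $I\times E$, and satisfies $\dist((ae,be),\cG_I)<\varepsilon$.
\end{lem}
\begin{proof}
Let $Q=I'\times E'$ be a box and $0<\theta<1$. We claim that there are sets $F\subset Q$, with $|F|=\theta|Q|$ and with $F$ and $Q\setminus F$ finite unions of boxes, such that for $r=\one_F-\theta\one_Q$ the pair $(re,0)$ is arbitrarily close to $\cG_I$. We claim the same for the pair $(0,re)$.

For the first pair, we oscillate in space. As $\mu$ has no atoms, there are sets $E_j\subset E'$ that are independent and have probability $\theta$ for the normalized measure on $E'$. The functions $r_j=\one_{E_j}-\theta\one_{E'}$ are orthogonal and bounded in $L_2$, and so tend weakly to zero. By local compactness, $z_j=(1+\cA)^{-1}(r_je)\to0$ in $L_2$. Since $z_j$ is bounded in $L_1$ and in $L_\infty$, also $z_j\to0$ in $L_p$. For a smooth function $\varphi(t)$ with compact support in the interior of $I'$, the pair
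$$
\big(\cA(\varphi z_j),-\partial_t(\varphi z_j)\big)=(\varphi r_je-\varphi z_j,\,-\varphi'z_j)
$$
belongs to $\cG_I$. We first choose $\varphi$ close to $\one_{I'}$ in $L_p$, then $j$ large, and take $F=I'\times E_j$.

For the second pair, we oscillate in time. Divide $I'$ into $j$ equal intervals, let $I_j$ consist of the initial fraction $\theta$ of each of them, and put $r_j=\one_{I_j}-\theta\one_{I'}$. The primitive $R_j(t)=\int_0^tr_j$ vanishes outside $I'$, and $|R_j|\leq|I'|/j$. For $z\in X_1$, the choice $u=-R_jz$ shows that $(-R_j\cA z,r_jz)\in\cG_I$. We first choose $z$ close to $\one_{E'}e$ in $L_p$, then $j$ large, and take $F=I_j\times E'$.

The lemma now follows by induction on the number of splittings, starting from $(a,b)=0$. To split $P$ into $P_1$ and $P_2$, we add $(P_1-P_2)r$ on each box on which $(a,b)=P$. The new function equals $P_1$ on $F$ and $P_2$ on $Q\setminus F$. As $\cG_I$ is linear, the distance to $\cG_I$ increases by an arbitrarily small amount.
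\end{proof}

The laminates we need are of the staircase type used in \cite{Far,AFS}. For $K>1$, put $\kappa=1/K$ and
$$
H(a,b)=\min\{|Ka-b|,|\kappa a-b|\}.
$$

\begin{lem}\label{lem: staircase}
Let $K>1$, and let $p\geq p_+$ or $p\leq p_-$. There are laminates $\nu_\ell$ such that
$$
\int H(a,b)^p\,d\nu_\ell\Big/\int|a|^p\,d\nu_\ell\longrightarrow0\qquad\text{as }\ell\to\infty .
$$
\end{lem}
\begin{proof}
Let $\varsigma=1$ and $q=p_+$ in the first case, and $\varsigma=-1$ and $q=p_-$ in the second. Then $q=2/(1-\varsigma\kappa)$. Fix an integer $j_0$ with $(1-\kappa)(j_0+1)>1$, and put $P_j=(j,\varsigma j)$.

We first split the origin into $(\pm j_0,0)$. We describe what is done with $(j_0,0)$; the same is done, with all signs reversed, with $(-j_0,0)$. If $\varsigma=1$, we split $(j_0,0)$ into $P_{j_0}$ and $(j_0,-j_0)$. If $\varsigma=-1$, we split it into $P_{j_0}$ and $(j_0,\kappa j_0)$. Then, for $j=j_0,\dots,\ell-1$, we perform the two splittings
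\begin{align*}
P_j&=\theta_j\,(j+1,\varsigma j)+(1-\theta_j)\,(\varsigma\kappa j,\varsigma j),\\
(j+1,\varsigma j)&=\theta_j'\,P_{j+1}+(1-\theta_j')\,(j+1,\kappa(j+1)),
\end{align*}
where
$$
\theta_j=1-\frac{1}{(1-\varsigma\kappa)j+1},\qquad\theta_j'=1-\frac{1}{(1-\varsigma\kappa)(j+1)} .
$$
If $\varsigma=1$, we finally split $P_\ell$ into $(\ell,\kappa\ell)$ and $(\ell,K\ell)$. This defines $\nu_\ell$.

Since $\theta_j\theta_j'=1-q/j+O(j^{-2})$, the mass that reaches $P_j$ is $\asymp j^{-q}$, and the mass left at $(\varsigma\kappa j,\varsigma j)$ is $\asymp j^{-q-1}$. Thus, with $c>0$ independent of $\ell$,
$$
\int|a|^p\,d\nu_\ell\geq c\sum_{j=j_0}^{\ell-1}j^{p-q-1}.
$$
If $\varsigma=1$, this tends to infinity. In this case, $H$ vanishes at all atoms except $\pm(j_0,-j_0)$, so that $\int H^pd\nu_\ell$ is bounded. If $\varsigma=-1$, then $H$ vanishes at all atoms except $\pm P_\ell$, so that $\int H^pd\nu_\ell\leq C\ell^{p-q}$. The quotient is then $O(\ell^{p-q})$ for $p<q$ and $O(1/\log\ell)$ for $p=q$.
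\end{proof}

\begin{theorem}\label{thm: main}
Let $\cA=\sL^\sigma$, $\sigma\in(0,1]$, on an arbitrary Riemannian manifold or, more generally, let $\cA$ be a locally compact symmetric contraction generator. Let $1<p<\infty$.\\
{\em (i)} The norm of $(\partial_t-\cA)(\partial_t+\cA)^{-1}$ on $L_p(J\times\M,V)$ equals $p^*-1$.\\
{\em (ii)} Let $0<\lambda<\Lambda$ and $K=\sqrt{\Lambda/\lambda}$. Then $w\cA\in\MR_p(J)$ for every $w$ satisfying \eqref{eq: w} if and only if
$$
\frac{2K}{K+1}<p<\frac{2K}{K-1},
$$
and in this case \eqref{eq: MR est} holds. For every other $p$, there is a measurable function $w:J\times\M\to\{\lambda,\Lambda\}$ such that $w\cA\notin\MR_p(J)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem: L}, it suffices to treat the general case.

(ii) The sufficiency is Proposition~\ref{prop: sufficient}. Let $p\notin(p_-,p_+)$. Replacing $\cA$ by $\gamma\cA$, we may assume that $\lambda=\kappa$ and $\Lambda=K$. Choose disjoint open intervals $I^1,I^2,\dots$ in $J$, and fix $i\geq1$. By Lemma~\ref{lem: staircase}, there is a laminate $\nu$ with
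$$
\int H^p\,d\nu<i^{-p}\int|a|^p\,d\nu .
$$
Let $(a,b)$ be given by Lemma~\ref{lem: realize} for $I=I^i$. Then $\|H(a,b)\|_p<i^{-1}\|a\|_p$, and neither side depends on $\varepsilon$. On $I^i\times\M$, we define $w\in\{\kappa,K\}$ so that $|wa-b|=H(a,b)$. If $\varepsilon$ is small enough, we obtain $u_i\in\zE_1(J)$, vanishing outside $I^i$, with
$$
\|\partial_tu_i+w\cA u_i\|_p<i^{-1}\|\cA u_i\|_p .
$$
We do this for every $i$, and put $w=K$ on the rest of $J\times\M$. Then the operator $\partial_t+w\cA:\zE_1(J)\to\bE_0(J)$ is not bounded from below. So it is not an isomorphism.

(iii.e., the norm in (i)) The upper bound is \eqref{eq: Cayley}. Let $p\neq2$, and choose $K>1$ with $k(p^*-1)=1$, together with $\lambda=1/K$ and $\Lambda=K$. If the norm were smaller than $p^*-1$, the Neumann series in the proof of Proposition~\ref{prop: sufficient} would converge for every $w$ satisfying \eqref{eq: w}. As $p\in\{p_-,p_+\}$, this contradicts (ii). For $p=2$, we take $u=\varphi z\neq0$ with a real $\varphi\in C_0^\infty(J)$ and $z\in X_1$. Then $\re\langle\partial_tu,\cA u\rangle=0$, and equality holds in \eqref{eq: Cayley}. This proves (i).
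\end{proof}

\section{Applications}\label{sec: appl}

In this section, $\M$ is a closed manifold, $V$ is a tensor bundle or $\M\times\C^N$, $\a\in C^\infty(\M)$ and $\cA=\sL^\sigma$. By \eqref{eq: trace}, \eqref{eq: domains} and the Sobolev embedding theorem,
\begin{equation}\label{eq: embedding}
\bE_1(J)\hookrightarrow C([0,T],X_{1/p,p})\hookrightarrow C([0,T],C(\M,V))\qquad\text{if}\quad p>1+\frac{n}{2\sigma}.
\end{equation}
Thus Theorem~\ref{thm: main} controls the supremum norm of a solution as soon as $p_+>1+n/(2\sigma)$, that is, as soon as
\begin{equation}\label{eq: K condition}
(n-2\sigma)K<n+2\sigma .
\end{equation}
This is no restriction if $n\leq2\sigma$. It reads $\Lambda/\lambda<9$ for $n=2$, $\sigma=1/2$, and $\Lambda/\lambda<25$ for $n=3$, $\sigma=1$.

We will use the following local existence result.

\begin{theorem}[{\rm Cl\'ement and Li, \cite[Theorem~2.1]{CL}}]\label{thm: CL}
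Let $\mathcal C:X_{1/p,p}\to\L(X_1,X_0)$ and $F:X_{1/p,p}\to X_0$ be locally Lipschitz continuous, and let $u_0\in X_{1/p,p}$ be such that $\mathcal C(u_0)\in\MR_p(J)$. Then there is $T_1>0$ such that $\partial_tu+\mathcal C(u)u=F(u)$, $u(0)=u_0$, has a unique solution in $\bE_1((0,T_1))$.
\end{theorem}

\subsection{Quasilinear systems and fractional porous medium systems}

We consider the strongly coupled system
\begin{equation}\label{eq: quasilinear}
\left\{\begin{aligned}
\partial_tu+w(u)\sL^\sigma u&=F(u)&&\text{on}&&(0,\infty)\times\M;\\
u(0)&=u_0&&\text{on}&&\M.
\end{aligned}\right.
\end{equation}
Here $w:V\to{\rm End}(V)$ and $F:V\to V$ are continuous, preserve the base point, and are Lipschitz continuous in the fibre variable, uniformly on bounded subsets of $V$. We assume that $w(\xi)$ is Hermitian and that
$$
\lambda\leq w(\xi)\leq\Lambda,\qquad|F(\xi)|\leq C(1+|\xi|),\qquad\xi\in V.
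$$

\begin{theorem}[Global well-posedness]\label{thm: quasilinear}
Assume \eqref{eq: K condition}, and let $p\in(p_-,p_+)$ satisfy $p>1+n/(2\sigma)$. For every $u_0\in B^{2\sigma-2\sigma/p}_{p,p}(\M,V)$, problem \eqref{eq: quasilinear} has a unique global solution with
$$
u\in H^1_p((0,T),L_p(\M,V))\cap L_p((0,T),H^{2\sigma}_p(\M,V))\qquad\text{for all }T<\infty .
$$
In particular, $u$ is continuous on $[0,\infty)\times\M$.
\end{theorem}
\begin{proof}
Since $X_{1/p,p}\hookrightarrow C(\M,V)$, the maps $\mathcal C(v)=w(v)\cA$ and $F$ satisfy the Lipschitz conditions of Theorem~\ref{thm: CL}. By Theorem~\ref{thm: main}, $\mathcal C(v)\in\MR_p(J)$ for every $v\in X_{1/p,p}$. So there is a unique solution on a maximal interval $[0,T_*)$. Suppose that $T_*<\infty$.

Choose $u^*\in\bE_1((0,T_*))$ with $u^*(0)=u_0$. The function $z=u-u^*$ vanishes at $t=0$ and solves
$$
\partial_tz+w(u)\cA z=F(u)-\partial_tu^*-w(u)\cA u^* .
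$$
We apply \eqref{eq: MR est} on $(0,t)$, $t<T_*$, with the coefficient $w(u)$. With $C$ independent of $t$, this gives
\begin{equation}\label{eq: apriori}
\int_0^t\big(\|\partial_tz\|_p^p+\|\cA z\|_p^p\big)\,ds\leq C\Big(1+\int_0^t\|z\|_p^p\,ds\Big).
\end{equation}
Since $\|z(t)\|_p^p\leq T_*^{p-1}\int_0^t\|\partial_tz\|_p^p\,ds$, Gronwall's inequality shows that $\|z(t)\|_p$ is bounded on $[0,T_*)$. By \eqref{eq: apriori}, $u\in\bE_1((0,T_*))$. By \eqref{eq: trace}, $u(t)$ converges in $X_{1/p,p}$ as $t\to T_*$. Theorem~\ref{thm: CL} then extends $u$ beyond $T_*$, which is a contradiction.
\end{proof}

The theorem covers the nondegenerate fractional porous medium system
\begin{equation}\label{eq: PME}
\partial_tu+\sL^\sigma\Phi(u)=0
\end{equation}
for real tensor fields $u$. Here $\Phi$ is the fibrewise gradient of a $C^3$-function whose fibrewise Hessian $D\Phi$ satisfies $\lambda\leq D\Phi\leq\Lambda$. Indeed, $\Phi$ is a diffeomorphism of each fibre, and $u$ solves \eqref{eq: PME} if and only if $v=\Phi(u)$ solves \eqref{eq: quasilinear} with $w(v)=D\Phi(\Phi^{-1}(\re v))$ and $F=0$. For real data, $v$ is real by uniqueness. Hence, under \eqref{eq: K condition} and with $p$ as above, \eqref{eq: PME} has a global continuous strong solution whenever $\Phi(u_0)\in B^{2\sigma-2\sigma/p}_{p,p}(\M,V)$. Neither a sign nor a smallness condition is imposed on $u_0$.

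\subsection{Reaction-diffusion systems with mass dissipation}

Let $V=\M\times\C$, and consider
\begin{equation}\label{eq: RD}
\left\{\begin{aligned}
\partial_tu_i+d_i\sL^\sigma u_i&=R_i(u_1,\dots,u_m)&&\text{on}&&(0,\infty)\times\M;\\
u_i(0)&=u_{i,0}&&\text{on}&&\M,
\end{aligned}\right.
\end{equation}
for $i=1,\dots,m$, with constants $d_i\in[\lambda,\Lambda]$ and nonnegative data $u_{i,0}\in C(\M)$. We assume that $R:\R^m\to\R^m$ is locally Lipschitz continuous and that, for some $r>1$ and all $\xi\in[0,\infty)^m$,
\begin{equation}\label{eq: R}
R_i(\xi)\geq0\ \text{ if }\xi_i=0,\qquad\sum_{i=1}^mR_i(\xi)\leq0,\qquad|R(\xi)|\leq C(1+|\xi|^r).
\end{equation}
The semigroup $e^{-t\cA}$ is positive and strongly continuous on $C(\M)$. So, by the standard fixed point argument, \eqref{eq: RD} has a unique nonnegative continuous mild solution on a maximal interval $[0,T_*)$, and this solution is unbounded if $T_*<\infty$.

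For $\sigma=1$, global existence is known for quadratic growth \cite{FMT}, and for higher growth if the $d_i$ are sufficiently close to each other, cf. \cite{CDF}. In general, mass dissipation does not prevent blow-up \cite{PS}. The following theorem gives an explicit closeness condition. Its first step is the $L_p$-estimate of the duality method, now in the range \eqref{eq: intro range}.

\begin{theorem}\label{thm: RD}
Assume \eqref{eq: R}. If $T_*<\infty$, then $u\in L_p((0,T_*)\times\M)$ for every $p<p_+$. If
\begin{equation}\label{eq: RD condition}
(r-1)\Big(1+\frac{n}{2\sigma}\Big)<\frac{2\sqrt\Lambda}{\sqrt\Lambda-\sqrt\lambda},
\end{equation}
then $T_*=\infty$.
\end{theorem}
\begin{proof}
Suppose that $T_*<\infty$, and let $2\leq p<p_+$. We add a component $u_{m+1}\geq0$ with $d_{m+1}=\lambda$, zero initial value and right hand side $R_{m+1}=-\sum_{i\leq m}R_i(u)$. Put
$$
z=\sum_{i=1}^{m+1}u_i,\qquad U(t)=\int_0^t\sum_{i=1}^{m+1}d_iu_i\,ds .
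$$
Then $\partial_tU=wz$ for a measurable function $w$ with values in $[\lambda,\Lambda]$. Integrating the equations in time and adding them gives $U(t)\in X_1$ and $z+\cA U=z(0)$. Hence $U\in\zE_1((0,t))$ for every $t<T_*$, and
$$
\partial_tU+w\cA U=wz(0).
$$
By \eqref{eq: MR est}, $\lambda\|z\|_{L_p((0,t)\times\M)}\leq\|\partial_tU\|_{L_p((0,t)\times\M)}\leq Ct^{1/p}\|z(0)\|_p$. This proves the first assertion.

The right hand side of \eqref{eq: RD condition} is $p_+$. Under this condition, we can thus choose $p\in[2,p_+)$ such that $q=p/(r-1)>1+n/(2\sigma)$. We apply Proposition~\ref{prop: constant} and \eqref{eq: embedding}, with the exponent $q$ and on the interval $(0,T_*)$, to the right hand sides $\one_{(0,t)}R_i(u)$. With $C$ independent of $t<T_*$, we obtain
$$
\|z(t)\|_\infty^q\leq C+C\int_0^t\!\int_\M z^{rq}\,d\mu\,ds\leq C+C\int_0^t\|z(s)\|_p^p\,\|z(s)\|_\infty^q\,ds .
$$
As $\|z(\cdot)\|_p^p$ is integrable on $(0,T_*)$, Gronwall's inequality shows that $z$ is bounded. This contradicts $T_*<\infty$.
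\end{proof}

For instance, cubic systems with $n=3$ and $\sigma=1$ have global solutions for all nonnegative continuous data whenever $\max_id_i<\frac{25}{9}\min_id_i$.

\end{document}
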